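\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CH}{\mathbb{CH}^2}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Kcal}{\mathcal{K}}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Normal rulings and minimal Lagrangian surfaces]{Normal rulings and the asymptotic Plateau problem for minimal Lagrangian surfaces in $\CH$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the asymptotic Plateau problem for oriented minimal Lagrangian surfaces in the complex hyperbolic plane. A smooth Legendrian link at infinity bounds such a surface, of finite topology and possibly branched, if and only if its front has an oriented normal ruling. Equivalently, the HOMFLYPT bound on its Thurston--Bennequin number is sharp. For a generic link the surfaces of largest Euler characteristic are immersed, and their number, counted without signs, is a coefficient of the HOMFLYPT polynomial. In particular we determine the number of minimal Lagrangian disks bounded by a generic Legendrian knot.
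\end{abstract}

\maketitle

\section{Introduction}

The equations for a minimal Lagrangian submanifold are overdetermined, but they are consistent when the ambient manifold is K\"ahler--Einstein \cite{Bry87}. If the Einstein constant is negative, compact immersed solutions are strictly stable \cite{Oh90} and persist under deformation \cite{Lee98,LP17}. It is much harder to decide when a solution exists. This is the Lagrangian Plateau problem \cite{SW01}, and the conjectures of Thomas--Yau and Joyce \cite{TY02,Joy15} suggest that its answer should be a statement of symplectic topology. We answer it for surfaces in the complex hyperbolic plane $\CH$ with prescribed boundary at infinity.

Loftin and McIntosh \cite{LM13} and Huang, Loftin and Lucia \cite{HLL13} construct minimal Lagrangian surfaces in $\CH$ from a closed hyperbolic surface and a holomorphic cubic differential $q$, by solving
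\[
\Delta u+2-2e^u-16\|q\|^2e^{-2u}=0 .
\]
The equivariant solutions are parametrized by Higgs bundles in \cite{LM19}. These methods control the position of a surface in $\CH$ only when its curvature is small, and the geometry of the other solutions is left open in \cite{HLL13}. There are also symmetric examples \cite{CMU02}, but few further complete ones; see the discussion in \cite{BB23}.

In real hyperbolic space every link at infinity bounds a minimal surface \cite{And82}. The degree theory of Tomi and Tromba \cite{TT78} was adapted to that setting by Alexakis and Mazzeo \cite{AM10} and by Fine \cite{Fin21}. Fine proved that a signed count of minimal disks in $\mathbb H^4$ is a knot invariant, and suggested a relation with the HOMFLYPT polynomial. In the Lagrangian problem we find that existence is obstructed, that the count has no signs, and that it can be computed.

We use the following conventions.
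\begin{enumerate}
\item $\CH$ has holomorphic sectional curvature $-4$ and K\"ahler form $\omega$. A \emph{link} is a smooth oriented Legendrian link in $S^3=\partial\CH$. Links carry the $C^\infty$ topology.
\item A \emph{solution} $L$ \emph{spanning} $\Lambda$ is a continuous map $f:\Sigma\to\CH\cup S^3$ from a compact oriented surface, possibly disconnected, taken up to reparametrization. It maps $\partial\Sigma$ onto $\Lambda$ by an orientation preserving homeomorphism. On each component of the interior it is a branched minimal Lagrangian immersion into $\CH$, that is, a nonconstant weakly conformal harmonic map with $f^*\omega=0$. We put $\chi(L)=\chi(\Sigma)$. No further regularity is assumed at infinity.
\item Consider a front of $\Lambda$ in the $(x,z)$-plane whose cusps and crossings have distinct $x$-coordinates. A \emph{ruling} $R$ pairs, over each other value of $x$, the rightward strands with the leftward strands. The two strands of a cusp are paired with each other, and the two strands of a crossing are not. Pairs persist as $x$ varies, except that the two strands of a crossing may exchange partners. Such a crossing is a \emph{switch}, and next to it the vertical intervals spanned by the two pairs must be disjoint or nested. We put
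\[
\chi(R)=\tfrac12\#\{\text{cusps}\}-\#\{\text{switches}\}.
\]
These are the oriented normal rulings of Chekanov--Pushkar' and Fuchs \cite{CP05,Fuc03}.
\end{enumerate}

Our main result is the following.

\begin{theorem}\label{main}
Let $\Lambda$ be a link.
\begin{enumerate}
\item $\Lambda$ is spanned by a solution if and only if it has a ruling.
\item Suppose that it has one. Let $k$ be the largest value of $\chi(R)$, and $N$ the number of rulings attaining it. Then $k$ is the largest Euler characteristic of a solution spanning $\Lambda$. For an open dense set of links Legendrian isotopic to $\Lambda$, there are exactly $N$ solutions with $\chi=k$, and they are immersed.
\item Some link Legendrian isotopic to $\Lambda$ has only immersed solutions, and these are in bijection with the rulings of $\Lambda$. The bijection preserves $\chi$.
\end{enumerate}
\end{theorem}

The proof rests on a first order form of the equations (Proposition \ref{structure}), which makes every solution a pseudoholomorphic curve in a four-manifold. It resembles Joyce's reduction for $U(1)$-invariant special Lagrangian threefolds \cite{Joy05}. We first show that the count in (ii) is a Legendrian invariant, following the scheme of \cite{TT78,Fin21}; the work here lies in compactness and in the treatment of branch points. We then stretch the front horizontally. The level curves of $x$ on a solution pair the strands, and the condition on switches comes from positivity of intersections. Conversely, each ruling is realized exactly once by gluing.

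As an application, let $P_\Lambda(\mathsf a,\mathsf z)$ be the HOMFLYPT polynomial, with $\mathsf aP_+-\mathsf a^{-1}P_-=\mathsf zP_0$ and $P=1$ on the unknot. One always has $\tb(\Lambda)\le-\deg_{\mathsf a}P_\Lambda-1$. Rutherford \cite[\S4]{Rut06} proved that the coefficient of $\mathsf a^{-\tb(\Lambda)-1}$ in $P_\Lambda$ is $\sum_R\mathsf z^{1-\chi(R)}$. Theorem \ref{main} therefore gives:

\begin{cor}
A link $\Lambda$ is spanned by a solution if and only if
\[
\tb(\Lambda)=-\deg_{\mathsf a}P_\Lambda-1 .
\]
For an open dense set of Legendrian knots, the number of minimal Lagrangian disks spanning $\Lambda$ is the coefficient of $\mathsf a^{-\tb(\Lambda)-1}\mathsf z^0$ in $P_\Lambda$.
\end{cor}

For example, a stabilized link is spanned by no solution of any genus. Every unknot with $\tb=-1$ is spanned by a disk, and a generic one by exactly one. A generic positive $(2,2n+1)$ torus knot of maximal $\tb$ is spanned by exactly $n+1$ disks.

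We do not prove that the generic number of solutions with $\chi<k$ is a Legendrian invariant, since necks can pinch in such families. If it is, part (iii) gives its value.

\subsection*{Plan of the paper}
In \S2 we derive the structure equation and describe its translation invariant solutions. In \S3 we prove regularity at infinity and compactness, and in \S4 invariance under Legendrian isotopy. In \S5 we extract a ruling from a solution. In \S6 we reverse this construction and complete the proof.

\section{Minimal Lagrangian surfaces in $\CH$}

\subsection{Horospherical Coordinates}
A link, or an isotopy of links, misses some point of $S^3$. Sending that point to infinity identifies $\CH$ with $\{(x,p,z,y):y>0\}$, and the rest of $S^3$ with $\R^3=\{y=0\}$, with contact form $\alpha=dz-p\,dx$; see \cite{Gol99}. The forms
\[
e^1=\frac{dx}y,\qquad e^2=\frac{dp}y,\qquad e^3=\frac{2\alpha}{y^2},\qquad e^4=\frac{dy}y
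\]
are an orthonormal coframe, $\omega=\frac12de^3$, and $\Psi=(e^1+ie^2)\wedge(e^3+ie^4)$ has type $(2,0)$. We put $w=x+ip$ and call $z$ the \emph{height}. A \emph{similarity} is an isometry composed of Heisenberg translations, rotations of $w$, and dilations $(w,z,y)\mapsto(cw,c^2z,cy)$.

For $q=(a,b,c)\in\R^3$ define $\rho_q\ge0$ by
\[
\rho_q^4=\big((x-a)^2+(p-b)^2+y^2\big)^2+4\big(2(z-c)-(p+b)(x-a)\big)^2 .
\]
The inversion centered at $q$ is a holomorphic isometry which pulls $y$ back to $y/\rho_q^2$.

\subsection{The Structure Equation}
Let $Y=\CH\times\R/2\pi\mathbb Z$, with contact form $\lambda=d\theta+3e^3$ and metric $\sum(e^j)^2+\lambda^2$. It is the unit circle bundle of the canonical bundle, so it is homogeneous. The \emph{angle} $\theta$ of an oriented Lagrangian immersion $f$ is defined by $if^*\Psi=e^{i\theta}dA$. One computes $d\Psi=-3ie^3\wedge\Psi$, and hence $\nabla\Psi=-3ie^3\otimes\Psi$. Now $f$ is minimal exactly when $e^{-i\theta}\Psi$ is parallel along $f$ \cite{Bry87}, that is, when its \emph{lift} $(f,\theta)$ is Legendrian. In particular $\theta$ extends smoothly over branch points. The lift is then a minimal surface in $Y$, which we also denote by $L$. Put
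\[
\zeta=s+it=\tfrac13y^{-3}e^{i\theta},\qquad \beta=\tfrac16y^2\lambda=dz-p\,dx+\tfrac16y^2d\theta .
\]

\begin{pro}\label{structure}
A nonconstant map from a connected Riemann surface to $Y$ is the lift of a branched minimal Lagrangian immersion if and only if $\beta=0$ and
\begin{equation}\label{CR}
d\zeta=y^{-4}*dw .
\end{equation}
In that case $|\nabla w|=y$ and $\Delta y^{-2}=6y^{-2}$.
\end{pro}

\begin{proof}
Let $E=ie^{-i\theta}(e^1+ie^2)$ and $F=e^3+ie^4$. The map is conformal and Lagrangian with angle $\theta$ exactly when $(E,F)$ is obtained from an oriented conformal coframe by a matrix in $SU(2)$. This says that $\bar F=*E$. When $e^3=-d\theta/3$ it becomes $*dw=e^{i\theta}(\frac i3y\,d\theta-dy)$, which is \eqref{CR}. The rows of the matrix are unit vectors, so $|\nabla w|=y$ and $|e^3|^2+|e^4|^2=1$ in the induced metric. Finally, the real part of $e^{-i\theta}d(y^4*d\zeta)=0$ is $\Delta y=-3y|e^3|^2$, which gives the last formula.
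\end{proof}

Write $Y=W\times\R_z$, where $W=\{(x,s,p,t):\zeta\neq0\}$. Equation \eqref{CR} says that the projection to $W$ is holomorphic for the almost complex structure whose $(1,0)$-forms are
\[
dx+iy^4ds,\qquad dp+iy^4dt .
\]
The fibers of $(x,s):W\to\R^2$ are holomorphic. Adding the form $\beta+i\,dr$ gives an almost complex structure on $Y\times\R_r$, for which $L\times\{0\}$ is holomorphic. On any holomorphic curve in $Y\times\R$ we have $d\beta=dx\wedge dp-y^8ds\wedge dt=0$ and $dr=*\beta$. So $r$ is harmonic, and $\beta=0$ if $r$ is constant.

Call a function $u$ on $L$ \emph{weighted harmonic} if $d(y^{-4}*du)=0$. Such functions satisfy the maximum principle. They include $x$ and $p$, by \eqref{CR}. They include $y^2u$ whenever $\Delta u=6u$, and hence $\rho_q^4$. Along a regular level curve of $x$ the function $s$ is strictly monotone. So regular level sets are unions of \emph{level arcs}, which we orient by increasing $s$. Critical points of $x$ are isolated, and near each of them $(x,s)$ is a branched cover of degree at least two.

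\subsection{Strips}
The hypersurface $\{p=0\}\subset Y$ is foliated by the translation invariant solutions $dt=\beta=0$; compare \cite{CMU02}. A leaf with $t\ne0$ is a graph over the $(x,s)$-plane, and we call it a \emph{strip}. At infinity it has two horizontal \emph{edges}: a rightward one at $s=-\infty$ and a leftward one at $s=+\infty$. Let $\ell$ be the height of the leftward edge minus that of the rightward edge. Integrating $dz=-\frac16y^2d\theta$, with $y^3=\sin\theta/(3t)$, gives
\begin{equation}\label{width}
t=c_0\sgn(\ell)\,|\ell|^{-3/2},\qquad \max y=c_1|\ell|^{1/2},
\end{equation}
for positive constants $c_0,c_1$. The leaves with $t=0$ are the totally geodesic \emph{vertical planes} $\{p=0,\ z=\text{const}\}$, with their two orientations. Those at height zero are denoted $V^+$ (with $s<0$ and a rightward edge) and $V^-$.

\section{A Priori Estimates}

\subsection{Barriers and area}

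\begin{lem}\label{barrier}
\textup{(a)} If $L$ spans $\Lambda$ and $(q,y)\in L$, then $\rho_q(q')\le y$ for some $q'\in\Lambda$. In particular $(q,y)$ is at bounded distance from $(q',y)$.

\textup{(b)} Let $L_n$ span $\Lambda_n$, and suppose that all limit points of the $\Lambda_n$ lie in $\{p=0,\ z\in Z\}$, with $Z$ finite. Then all limit points of the $L_n$ satisfy $p=0$ and $\dist(z,Z)\le y^2/4$.
\end{lem}

\begin{proof}
The maximum principle gives $\rho_q\ge\min_\Lambda\rho_q$ on $L$, and (a) follows. For (b), take $q=(0,b,0)$. Then $\rho_q^4\ge b^4$ on $\{p=0\}$, while $\rho_q^4=b^4-4b^3p+O(b^2)$ at a fixed point. Letting $b\to\pm\infty$ gives $p=0$ at any limit point $(x,p,z,y)$. Taking $q=(x,0,z)$ then gives $y^4\ge16\dist(z,Z)^2$.
\end{proof}

By an \emph{area bound} we mean a bound for the area of $L$, with multiplicity, in all unit balls of $\CH$.

\begin{lem}\label{area}
Let $x_1,x_2$ be independent real linear functions of $w$. If almost every level set of each on $L$ has at most $n$ components, then $L$ has an area bound depending only on $n,x_1,x_2$. Every solution has an area bound.
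\end{lem}

\begin{proof}
Let $s_j$ be the corresponding linear functions of $\zeta$. Then $(x_j,s_j)$ has multiplicity at most $n$ almost everywhere, and by Proposition \ref{structure}
\[
dA=y^{-2}|\nabla w|^2dA\le Cy^2(dx_1\wedge ds_1+dx_2\wedge ds_2).
\]
On a unit ball centered at level $y_0$, the $x_j$ vary by $O(y_0)$ and $s_j=O(y_0^{-3})$. The first claim follows.

For the second, choose $x_j$ to be Morse on $\Lambda$. The number of points of $\Lambda$ on a level is then bounded, and these points cut $\partial\Sigma$ into at most $n_1$ pieces, say. Each end of a level arc converges to one of these points. Take any $a$ arcs of one regular level. By the maximum principle, each component of their complement in $\Sigma$ contains a piece of $\partial\Sigma$, so there are at most $n_1$ components. Euler's formula gives $a\le n_1-\chi(\Sigma)$.
\end{proof}

\begin{lem}\label{flat}
In Lemma \ref{barrier}\textup{(b)}, suppose that the $L_n$ have a common area bound. Then a subsequence of the lifts converges, as varifolds and locally in the Hausdorff sense, to a finite sum of strips and vertical planes, with positive integer multiplicities and with edges at heights in $Z$. The convergence is smooth and single sheeted near a leaf of multiplicity one.
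\end{lem}

\begin{proof}
Since $p\to0$ locally uniformly and $p$ is weighted harmonic, Caccioppoli's inequality gives $\int|\nabla p|^2\to0$ on compact sets. By \eqref{CR} the same holds for $t$. So the oriented tangent planes converge in $L^2$ to those of the foliation of \S2.3. A limit of the currents $L_n$ is thus an integral cycle positively tangent to that foliation, and there is no loss of mass. In a foliation chart such a cycle is the product of a leaf with a transverse measure, and integrality makes this measure atomic with integer weights. Lemma \ref{barrier} locates the edges. The monotonicity formula gives Hausdorff convergence, and Allard's theorem \cite{All72} gives the last assertion.
\end{proof}

\subsection{Regularity at infinity}

\begin{pro}\label{reg}
Let $L_n$ be solutions with a common area bound, spanning links $\Lambda_n$ which converge smoothly, with multiplicity one, to an embedded arc near a point $q$. Let $q_n\in\Lambda_n$ tend to $q$, and let $y_n\to0$. Normalize by the similarity taking $(q_n,y_n)$ to $(0,1)$ and the oriented tangent of $\Lambda_n$ to the positive $x$-direction. Then the lifts converge smoothly, with multiplicity one, to $V^+$.
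\end{pro}

\begin{proof}
The normalized links converge to the $x$-axis. By Lemma \ref{flat}, every limit is $a^+V^++a^-V^-$ for some integers $a^\pm\ge0$.

First let $L_n=L$ be independent of $n$. By Lemma \ref{barrier}(a) and Hausdorff convergence, wherever $y$ is small, $-e^{i\theta}$ is close to plus or minus the unit tangent $dw/|dw|$ of $\Lambda$ nearby. The sign is constant on an annular neighborhood of each circle of $\partial\Sigma$, so $a^+a^-=0$. Let $\pi$ be a retraction of a neighborhood of $\Lambda$ onto $\Lambda$, whose fibers are pieces of the vertical planes of $\R^3$ normal to the projection of $\Lambda$ to the $w$-plane. The map $(\pi,y)$ is proper over $\Lambda\times[0,y_0)$ for small $y_0$, and is a homeomorphism on $\partial\Sigma$. So its degree is one. This degree is also $a^+-a^-$, whence $(a^+,a^-)=(1,0)$.

In general, record the areas of the normalized $L_n$ near $V^+$ and near $V^-$, using fixed cutoff functions scaled so that they give $(a^+,a^-)$ in the limit. For fixed $n$ this pair depends continuously on $y_n$, and it tends to $(1,0)$ as $y_n\to0$. If some limit were different from $(1,0)$, we could decrease the $y_n$ so that the pair stays at distance $\frac12$ from $(1,0)$. This contradicts integrality.
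\end{proof}

So near infinity a solution is a graph over the cylinder $\Lambda\times\R_+$, decaying with all derivatives. It has finitely many branch points and bounded geometry away from them. At each point of $\Lambda$ where $dx\ne0$ there ends exactly one level arc of $x$, with $s\to-\infty$ on rightward strands and $s\to+\infty$ on leftward strands. In particular \emph{the area bound depends only on the numbers of critical points of $x_1$ and $x_2$ on $\Lambda$}, and so it is locally uniform in $\Lambda$.

\subsection{Compactness}
We use Gromov compactness in the following form \cite[Theorem A]{Fis11}. Consider compact holomorphic curves of bounded area and genus in a compact almost Hermitian manifold, with boundaries in its boundary. After an arbitrarily small trimming near the boundary, a subsequence converges to a nodal curve.

\begin{pro}\label{compact}
Let $L_n$ span $\Lambda_n\to\Lambda$, with $\chi(L_n)=k$. A subsequence converges to a solution $L$ spanning $\Lambda$ with $\chi(L)\ge k$. If $\chi(L)=k$, then after reparametrization the maps and conformal structures converge smoothly on compact sets.
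\end{pro}

\begin{proof}
By Proposition \ref{reg}, the parts $\{y\le y_0\}$ are collars with uniform estimates, for some $y_0$ independent of $n$. The remaining parts lie in a fixed compact set, by the maximum principle, and have bounded area and genus. Apply Gromov compactness in $Y\times\R$. Closed components of the limit are constant, being harmonic in $\CH$. Discard them and normalize the nodes to obtain $L$.

Topologically, we have removed connected subsurfaces $S_j$ with $b_j\ge1$ boundary circles and capped these circles by disks. This raises $\chi$ by $\sum(b_j-\chi(S_j))\ge0$. Equality forces every $S_j$ to be a disk, and then the stable limit has no nodes.
\end{proof}

We give the set of solutions of a fixed Euler characteristic the topology of this smooth convergence, together with convergence of the links.

\section{Invariance under Legendrian Isotopy}

\subsection{Immersed solutions}
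Let $F=(f,\theta)$ be a Legendrian immersion of an oriented surface in $Y$. Then $f$ is Lagrangian, and we define the \emph{defect} of $F$ to be the angle of $f$ minus $\theta$. It vanishes exactly when $F$ is the lift of a minimal Lagrangian immersion.

Suppose that $F$ is complete and has \emph{bounded geometry}, meaning that its second fundamental form is bounded with all derivatives. The Legendrian neighborhood theorem identifies nearby Legendrian immersions with the $1$-jet graphs of small functions $u$, with uniform bounds since $Y$ is homogeneous. We arrange that the first order displacement is $u\,\partial_\theta$ plus the horizontal lift of $\frac i6\nabla u$. Relative to parallel transport the angle then varies by $\frac16\Delta u$ \cite{Oh90}, so the linearized defect is $\frac16(\Delta-6)u$. By the maximum principle and Schauder estimates, $\Delta-6$ is uniformly invertible from bounded $C^{2,1/2}$ functions to bounded $C^{0,1/2}$ functions. The inverse function theorem gives:

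\begin{lem}\label{ift}
There are $\epsilon,C>0$, depending only on the bounds for the geometry of $F$, with the following property. If the defect of $F$ has $C^1$ norm $\eta\le\epsilon/C$, then exactly one graph with $\|u\|_{C^{2,1/2}}\le\epsilon$ has zero defect, and $\|u\|_{C^{2,1/2}}\le C\eta$.
\end{lem}

The same holds on a surface with compact boundary, with small Dirichlet or Neumann data on each boundary circle. Since $u$ is bounded in $C^1$, the boundary values at infinity are unchanged.

Let $h$ be a compactly supported contact Hamiltonian on $\R^3$, possibly time dependent, with time-one map $\phi_h$. Let $\Phi$ be the time-one map on $Y$ of the Hamiltonian $6\kappa(y)y^{-2}h$, where the cutoff $\kappa$ equals one near $y=0$. For small $y$,
\[
\Phi(q,y,\theta)=\big(\phi_h(q),\sqrt{c(q)}\,y,\theta\big),\qquad\text{where }\phi_h^*\alpha=c\,\alpha .
\]
In the coframe $e^1,\dots,e^4,d\theta$, the coefficients of $d\Phi$ are smooth up to $y=0$. So for small $h$, the map $\Phi$ distorts the geometry by a uniformly small amount, which depends smoothly on parameters.

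Let $L$ be an immersed solution spanning $\Lambda$. Lemma \ref{ift}, applied to $\Phi(L)$, gives a solution spanning $\phi_h(\Lambda)$. By Proposition \ref{reg}, any solution close to $L$ which spans $\phi_h(\Lambda)$ is a uniformly small graph over $\Phi(L)$, so it is this one. Thus \emph{the map from solutions to links is a local homeomorphism at every immersed solution.}

\subsection{Branch points}

\begin{pro}\label{branch}
Let $\Lambda_\sigma$, $\sigma\in[0,1]$, be a Legendrian isotopy, and fix a compact set of solutions spanning links $\Lambda_\sigma$. There is a finite dimensional space $\Hcal$ of Hamiltonians with the following property. Near the given set and $h=0$, the triples $(\sigma,h,L)$ with $L$ spanning $\phi_h(\Lambda_\sigma)$ form a $C^1$ manifold $\Mcal$ of dimension $\dim\Hcal+1$. Those with $L$ branched lie in the image of a $C^1$ map from a manifold of dimension $\dim\Hcal-1$.
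\end{pro}

\begin{proof}
The surjectivity conditions found below are open and survive enlarging $\Hcal$. So it suffices to treat one solution $L_0$, which we may assume is branched. Let $D'\subset D$ be unions of small concentric disks about its branch points. Away from the centers we use $1$-jet coordinates along $L_0$. Write $\mu=(\sigma,h)$, and let $\Phi_\mu$ be as above, carrying the boundary of $L_0$ to $\phi_h(\Lambda_\sigma)$ and equal to the identity near $D$.

\smallskip
\emph{Step 1: the outer problem.} For small $\varphi\in C^{2,1/2}(\partial D')$ there is a unique small function $u(\varphi,\mu)$ on $\Sigma\setminus D'$, with boundary value $\varphi$, whose graph is carried by $\Phi_\mu$ to a surface of zero defect. It depends smoothly on $(\varphi,\mu)$. Near $D$, its derivative in the direction $h$ is $6u_h$, where
\[
\Delta u_h=6u_h,\qquad u_h|_{\partial D'}=0,\qquad u_h-y^{-2}h\ \text{ is bounded}.
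\]

\smallskip
\emph{Step 2: the inner problem.} Fix a large $l$. For small $\psi\in C^l(\partial D)$, let $B_\psi\subset Y\times\{0\}$ consist of the $1$-jets based on $\partial D$ whose normal derivative is $\psi$. This three-manifold is totally real in $Y\times\R$. Indeed, it is transverse to $\ker\lambda$, and the intersection meets the complex line $TL_0$ in a real line and projects to a real line in $\ker\lambda/TL_0$.

Let $\Ncal$ be the set of pairs $(v,\psi)$, where $v:D\to Y\times\R$ is holomorphic and close to $L_0|_D$, with $v(\partial D)\subset B_\psi$, modulo M\"obius transformations. Since $r$ is harmonic it vanishes, so $v$ is the lift of a branched minimal Lagrangian disk. For fixed $\psi$ this is a standard Fredholm problem \cite[Appendix C]{MS12}. We claim that the linearization in $(v,\psi)$ is onto, and that the derivative of the $W$-component of $v$ at a branch point can be varied arbitrarily along $\Ncal$.

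Without boundary conditions, the linearized Cauchy--Riemann operator on a small disk is onto, and its kernel contains elements with any prescribed complex linear derivative at the center. The kernel also contains the variations that add a holomorphic function to $z+ir$, and the fields $dv(X)$ with $X$ holomorphic and zero at the center. Adding one of the first kind, we can make $\dot r=0$ on $\partial D$. Adding one of the second kind, we can keep the base point on $\partial D$. The remaining boundary condition defines $\dot\psi$. Neither correction changes the derivative of the $W$-component at a branch point, which proves the claim. So $\Ncal$ is a $C^1$ Banach manifold and $(v,\psi)\mapsto\psi$ is Fredholm.

\smallskip
\emph{Step 3: matching.} Over $D\setminus D'$, the image of $v$ is the graph of a function $u_v$. Put
\[
\Kcal(v,\mu)=\partial_n\,u(u_v|_{\partial D'},\mu)\big|_{\partial D}.
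\]
By interior regularity $\Kcal$ is a $C^1$ map into $C^{l+1}(\partial D)$, so $\psi-\Kcal$ is Fredholm. If $\psi=\Kcal(v,\mu)$, the inner and outer functions have the same Dirichlet data on $\partial D'$ and the same Neumann data on $\partial D$. They therefore agree on $D\setminus D'$ and define a solution. Conversely, every solution near $L_0$ arises once in this way, by cutting it along the curves over $\partial D$ and uniformizing the disks.

We show in Step 4 that the functions $\partial_nu_h|_{\partial D}$ are dense in $C^\infty(\partial D)$. For large $\Hcal$, it follows that $\psi-\Kcal$ is a submersion. By Step 2 it remains one when we adjoin the derivative of the $W$-component of $v$ at any one branch point, which has values in $\mathbb C^2$. So $\Mcal$ is a manifold, and the pairs consisting of a point of $\Mcal$ and a branch point form a manifold of dimension $\dim\Mcal+2-4$. Immersed solutions are therefore dense in $\Mcal$, and \S4.1 gives $\dim\Mcal=\dim\Hcal+1$.

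\smallskip
\emph{Step 4: density.} Let $\nu$ be a distribution on $\partial D$ annihilating every $\partial_nu_h$. For $g$ compactly supported outside $D$, let $\Gamma g$ be the bounded solution of $(6-\Delta)u=g$ on $\Sigma\setminus D'$ which vanishes on $\partial D'$. Then $\nu(\partial_n\Gamma g)=\int Gg$, where $\Delta G=6G$ outside $D$ and $G$ is bounded near infinity. It suffices to show that $G=0$. For any smooth Neumann data on $\partial D$ are approximated by such $\partial_n\Gamma g$: solve the mixed problem on $D\setminus D'$ and extend the solution with compact support.

Fix a component of the link, and a level curve $c$ of $y$ bounding a collar of it disjoint from $D$. For $h$ supported near this component, let $\tilde u_h$ solve $\Delta u=6u$ on the collar, vanish on $c$, and differ from $y^{-2}h$ by a bounded function. Extend it by zero. Then $u_h-\tilde u_h$ is, up to sign, the potential of the density $\partial_n\tilde u_h$ on $c$. Hence
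\begin{equation}\label{orth}
\int_cG\,\partial_n\tilde u_h=0 .
\end{equation}

We now count sign changes, in the manner of Sturm. Let $h$ restrict to a nonzero trigonometric polynomial of degree at most $m$ on the component. The function $y^2\tilde u_h$ is weighted harmonic, with boundary values $h$ and $0$. So each of its nodal domains reaches infinity at a point where $h$ has the same sign. As the collar is an annulus, $\partial_n\tilde u_h$ changes sign at most $2m$ times on $c$. It is real analytic, and it is not identically zero by unique continuation.

Suppose that $G|_c\not\equiv0$. It is real analytic, so for large $m$ we can divide $c$ into $2m+1$ arcs with no zeros of $G$ inside them. Some nonzero $h$ as above makes the integral of $G\,\partial_n\tilde u_h$ vanish over $2m$ of these arcs, and then over the last one by \eqref{orth}. So $\partial_n\tilde u_h$ changes sign inside every arc, a contradiction. Thus $G$ vanishes on $c$, then on the collar by the maximum principle, and then outside $D$ by unique continuation.
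\end{proof}

\subsection{The count}

\begin{theorem}\label{invariance}
Suppose that some link in a Legendrian isotopy class is spanned by a solution, and let $k$ be the largest Euler characteristic occurring in the class. Call a link of the class \emph{regular} if none of its solutions with $\chi=k$ is branched. Then the regular links are open and dense, and they all have the same number $N\ge1$ of solutions with $\chi=k$. Every link of the class has at least one.
\end{theorem}

\begin{proof}
The maximum exists because $\chi$ is at most the number of components of the link. Consider only solutions with $\chi=k$. By Proposition \ref{compact} and the maximality of $k$, the map from these solutions to links is proper. With \S4.1, this shows that the regular links are open, and that their number of solutions is finite and locally constant.

Given an isotopy $\Lambda_\sigma$, apply Proposition \ref{branch} to all solutions over it. The branched solutions project to a set of measure zero in $\Hcal$. So for almost every small $h$, the whole path $\phi_h(\Lambda_\sigma)$ is regular. This proves density and the constancy of $N$.

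Some link has a solution. Immersed solutions are dense in $\Mcal$, and each persists over an open set of links, so $N\ge1$. The last claim follows from density and properness.
\end{proof}

\begin{cor}\label{unknot}
For the unknot with $\tb=-1$ we have $k=N=1$.
\end{cor}

\begin{proof}
This class contains the boundary of a totally geodesic Lagrangian plane. On a solution with that boundary, the distance to the plane is subharmonic, and it tends to zero at infinity by Proposition \ref{reg}. So the solution is a proper conformal map to the plane. It is injective near infinity, hence an isomorphism.
\end{proof}

\section{From Solutions to Rulings}

\subsection{Long fronts}
Fix a generic oriented front $K$. After an isotopy that does not affect its rulings, we may assume that the strands are straight near each crossing. We may also mark finitely many values of $x$, at least one between any two consecutive singular points, near which all strands are horizontal.

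Let $\Lambda_{\delta,T}$ be the link obtained by stretching $x$ by the factor $1/\delta$, and then inserting horizontal segments of length $T\ge0$ over each marked value. We call the inserted intervals \emph{gaps}. The original coordinate of $K$, regarded as a function of $x$, is denoted $\bar x$.

\begin{theorem}\label{long}
There is $\delta_0>0$ such that for $\delta\le\delta_0$ and $T\ge0$, every solution $L$ spanning $\Lambda_{\delta,T}$ has the following properties.
\begin{enumerate}
\item Away from the singular points, the level arcs of $x$ pair the strands according to a ruling $R(L)$ of $K$.
\item $L$ is immersed, $x$ has one simple critical point near each switch and no others, and $\chi(L)=\chi(R(L))$.
\item For fixed $\delta$, the geometry of $L$ is bounded independently of $T$ and $L$.
\end{enumerate}
\end{theorem}

We use the adjunction formula for holomorphic curves in dimension four \cite{McD91,MW95}, in the following form. Let $C$ be a compact holomorphic curve in $W$ which $(x,s)$ maps properly, with degree two, onto a rectangle $\Pi$. Let $\xi_1,\xi_2$ be the two values of $\xi=p+it$ over a point, and suppose that they are distinct over $\partial\Pi$. Then
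\begin{equation}\label{adj}
\operatorname{wind}_{\partial\Pi}(\xi_1-\xi_2)^2=b+2d .
\end{equation}
Here $b=2-\chi(C)$ is the number of critical points of the projection, and $d\ge0$ is an integer which vanishes exactly when $C$ is an injective immersion. Indeed, the left side is the intersection number of $C$ with a small translate in the $p$-direction, and $\partial_x,\partial_p$ trivialize $TW$ as a complex bundle.

\subsection{Proof of Theorem \ref{long}}
For small $\delta$, each of $x$ and $x+p$ has one critical point on $\Lambda_{\delta,T}$ per cusp, and no others. So all solutions have a common area bound. The maximum principle gives $|p|\le C\delta$ on them.

Moreover $y$ is uniformly bounded. Otherwise, translate in $x$ and dilate so that the maximum of $y$ equals $1$ and occurs at $x=0$. The links accumulate only on the $x$-axis. By Lemmas \ref{barrier} and \ref{flat}, the limit is nonempty and consists of vertical planes, which contradicts $y\le1$.

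Now take any $\delta_n\to0$, any $T_n$, and any solutions $L_n$. We prove (i) and (ii) for large $n$.

\smallskip
\emph{Step 1: limits.} Translate by $x_n$, where $\bar x(x_n)\to\bar x_*$. By Lemma \ref{flat} and the bound on $y$, a subsequence converges to a sum of strips whose edges lie at the heights of $K$ over $\bar x_*$. Call a strand \emph{simple} if it does not meet a singular point over $\bar x_*$. By Proposition \ref{reg}, each simple strand is an edge of exactly one strip, which has multiplicity one and the matching direction. At most one height is not simple, so every strip has a simple edge.

Hence the convergence is smooth on compact sets, and along simple strands it is controlled up to infinity by Proposition \ref{reg}. In particular, critical points of $x$ can accumulate only at singular points of $K$, with $y\to0$. Elsewhere the level arcs pair the strands and vary continuously.

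\smallskip
\emph{Step 2: windows.} Consider a singular point, say $(\bar x_*,0)$, and call its two strands \emph{singular}. Choose $z_0$ so that the other strands have $|z|>2z_0$ over $\bar x_*$. Choose $y_0$ so that $y_0^2<z_0$ and every strip with $|\ell|\ge z_0$ rises above $2y_0$. Finally choose a short interval $I=[\bar x_-,\bar x_+]$ about $\bar x_*$. Over $I$ we require that the other strands stay in $|z|>2z_0$, that the singular ones stay in $|z|<z_0/2$, and that a strip joining the singular ones stays below $y_0/2$. At a crossing we also require them to be straight near $I$. Let
\[
U=L_n\cap\{\bar x\in I,\ y\le y_0,\ |z|\le z_0\}.
\]

By Lemma \ref{barrier}(b), $|z|<z_0$ on $U$. By Step 1, the \emph{top} $U\cap\{y=y_0\}$ consists of some number $a$ of curves, each a graph over all of $I$, along which $L_n$ is close to strips with a simple edge. Over either endpoint of $I$, $a$ is the number of singular strands whose partner is not singular. So $a$ is $0$ or $2$. A regular level arc in $U$ starts on a rightward strand or on a top curve with $s>0$. It ends on a leftward strand or on a top curve with $s<0$.

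\smallskip
\emph{Step 3: cusps and opposite crossings.} At a cusp, there are no singular strands over one endpoint of $I$. So $a=0$, and over the other endpoint the two strands are paired with each other. Each regular level set in $U$ has at most one arc. Thus $(x,s)$ has multiplicity at most one, and $x$ has no critical point in $U$.

At a crossing, suppose that $a=0$. Then every regular level set in $U$ is one arc, along which $s$ runs from $-\infty$ to $\infty$. So $(x,s)$ is a diffeomorphism from $U$ onto the product of an interval with $\R$. The two strands exchange order, so by \eqref{width} $t$ has opposite signs at the two ends of the segment $s=0$. Then $\zeta$ vanishes somewhere, which is impossible. So $a=2$.

If the crossing strands have opposite directions, one top curve has $s<0$ and the other has $s>0$. As $s$ increases along level arcs, one arc joins the rightward strand to the first curve, and the other joins the second curve to the leftward strand. Their ranges of $s$ are disjoint. Again $x$ has no critical point in $U$, and each strand keeps its partner.

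\smallskip
\emph{Step 4: parallel crossings.} Suppose that both strands have the same direction. Reversing all orientations if necessary, we take them to be rightward. Near the top, $U$ consists of two sheets $A$ and $B$, close to strips whose leftward edges have different heights. Label them so that $t_A>t_B$, which holds over all of $I$ if $I$ is short. By \eqref{width}, $t$ decreases as the partner moves upward from the crossing to $+\infty$, and then from $-\infty$ back to the crossing. Checking the three possible positions of the two partners, we find:
\begin{equation}\label{normal}
\text{the pairs are disjoint or nested}\iff\text{$A$ starts on the upper strand}.
\end{equation}

Fix $s_1$ below the values of $s$ on the top, and let $\Pi=\{\bar x\in I,\ -S\le s\le s_1\}$ with $S$ large, depending on $\delta_n$. Then $(x,s)$ maps a part of $U$ properly onto $\Pi$ with degree two, and this part contains all critical points of $x$ in $U$. The sheets $A$ and $B$ continue over the two vertical sides of $\Pi$. We compute the winding number in \eqref{adj}.

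Let $q$ be the point of one of the strands over $\bar x_\pm$, and $p_0$ its slope. For a small fixed $r_0$, the region $\{\rho_q<r_0\}$ meets the link only in this strand, where $p=p_0$. The maximum principle gives
\[
|p-p_0|\le2C\delta_n\,\rho_q^4/r_0^4\qquad\text{on }L_n\cap\{\rho_q<r_0\}.
\]
On the level arc ending at $q$ we have $\rho_q=O(y)$ near infinity, by Proposition \ref{reg}. The two slopes differ by a fixed multiple of $\delta_n$. So there is $s_2<s_1$, independent of $n$, such that on the vertical sides, for $s\le s_2$, the difference $p_A-p_B$ has the sign of the difference of the slopes.

On the rest of the vertical sides and on the upper side, $t_A-t_B>0$ by smooth convergence. On the lower side, if $S$ is large, the two sheets follow the two strands, and the difference of their values of $p$ never vanishes.

If each strand keeps its partner, then $p_A-p_B$ has the same sign at the two lower corners, and the winding number is $0$. Suppose instead that they exchange partners, with $A$ on the upper strand at both sides. Then $p_A-p_B$ is positive at the lower right corner and negative at the lower left corner. Going counterclockwise from the lower right corner, $\xi_A-\xi_B$ passes from the right half plane through the upper half plane into the left half plane, and stays there. It turns by $\pi$, so the winding number is $1$. With $A$ on the lower strand at both sides, the winding number is likewise $-1$.

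By \eqref{adj} the last case cannot occur. So by \eqref{normal} every exchange of partners is a switch satisfying the required condition, and this proves (i). In the other two cases \eqref{adj} gives $d=0$, with $b=0$ and $b=1$ respectively. Since a branch point is a critical point of $x$, the solution is immersed. Cutting along the level arcs over the marked values divides it into disks, with one cut arc for a cusp, four for a switch, and two otherwise. This gives $\chi(L)=\chi(R(L))$ and proves (ii).

\smallskip
\emph{Step 5: bounded geometry.} Fix $\delta\le\delta_0$ and take any sequence of solutions, with any $T_n$. Proposition \ref{reg} bounds the geometry near infinity. Elsewhere, translate in $x$ and take a Gromov limit. Over an interval containing at most one singular point the solutions consist of disks, so no nodes form and the maps converge smoothly.

A branch point of the limit is a critical point of $x$, hence a limit of critical points. So it lies over the rectangle $\Pi$ of a switch. By Proposition \ref{reg} we can choose $S$ independently of $T$, and the inequalities of Step 4 hold on $\partial\Pi$ with a margin independent of $T$. The limit therefore also has winding number $1$, and it is immersed by \eqref{adj}. This proves (iii). \qed

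\section{From Rulings to Solutions}

\begin{theorem}\label{bij}
For small $\delta$, and then for all large $T$, the map $L\mapsto R(L)$ is a bijection from the solutions spanning $\Lambda_{\delta,T}$ to the rulings of $K$.
\end{theorem}

\subsection{Local models}
Cut the front at the midpoints of the gaps into \emph{blocks}. A ruling groups the strands of each block into \emph{pieces} of three kinds: the two strands of a cusp; the two strands of a switch together with their partners; or any other pair of partners. By Theorem \ref{long}, the part of a solution over a block consists of one disk for each piece of its ruling.

Each piece can be completed to a closed front $K'$ by adding blocks which contain one cusp each and no crossings, the cusps joining partners. For a switch this is possible because the pairs are disjoint or nested. The front $K'$ has a single ruling. It is the two-cusped front of the unknot, up to at most one Reidemeister move of type I, so it represents the unknot with $\tb=-1$.

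Fix $\delta$ so that Theorem \ref{long} applies to $K$ and to the finitely many fronts $K'$. By Theorems \ref{invariance} and \ref{long} and Corollary \ref{unknot},
\begin{equation}\label{one}
\text{each link $\Lambda'_{\delta,T}$ obtained from a front $K'$ has exactly one solution.}
\end{equation}

A \emph{model} for a piece is a limit, as $T\to\infty$, of the disks over that piece in solutions for $K$ or for some $K'$. Every sequence of such disks has a subsequential limit, by Theorem \ref{long}(iii). So by \eqref{one} every piece has a model, and models are immersed with bounded geometry.

Apply Lemma \ref{flat} and Proposition \ref{reg} inside a gap. They show that, far from the ends of the gap, each sheet of a solution is close in $C^\infty$ to the strip joining its two strands. This closeness is uniform up to infinity, and uniform in $T$. There are two consequences. Each model is asymptotic to strips as $x\to\pm\infty$, uniformly in the same sense. And disks converging to a model are graphs over it, on their whole blocks, with norms tending to zero.

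\subsection{Proof of Theorem \ref{bij}}
Let $R$ be a ruling, and choose a model for each of its pieces. Translate the models into position along $\Lambda_{\delta,T}$. Over the middle unit interval of a gap, each pair of partners carries two sheets, one from each adjacent block. These are $1$-jet graphs over the same strip in $Y$, of functions that tend to zero in $C^\infty$ as $T\to\infty$. Interpolate between the two functions with a cutoff in $x$. The cutoff has bounded derivatives, because $y$ is bounded on the strip.

We obtain a complete Legendrian immersion $F_T$ with boundary $\Lambda_{\delta,T}$. Its geometry is uniformly bounded, and its defect tends to zero in $C^1$. For large $T$, Lemma \ref{ift} gives a solution at distance $o(1)$ from $F_T$, and its ruling is $R$. This proves surjectivity.

Next, each piece has only one model. Suppose that it had two. Carry out the same construction for its completion $K'$, once with each of them. The resulting solutions converge to the two different models, so they are distinct for large $T$. This contradicts \eqref{one}.

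Finally, consider any solutions with ruling $R$ along a sequence $T\to\infty$. Over each block they converge to the unique models. So they are graphs over $F_T$ with norms tending to zero, and by the uniqueness in Lemma \ref{ift} they are eventually the solutions constructed above. There are finitely many rulings, so this proves injectivity. \qed

\subsection{Proof of Theorem \ref{main}}
Let $K$ be a front of $\Lambda$, and choose $\delta$ and $T$ as in Theorem \ref{bij}. The link $\Lambda_{\delta,T}$ is Legendrian isotopic to $\Lambda$, and it satisfies (iii) by Theorems \ref{long} and \ref{bij}.

If $\Lambda$ is spanned by a solution, then so is $\Lambda_{\delta,T}$ by Theorem \ref{invariance}, and hence $K$ has a ruling. If $K$ has a ruling, then $\Lambda_{\delta,T}$ is spanned by a solution, and hence so is $\Lambda$. This proves (i).

The numbers $k$ and $N$ of Theorem \ref{invariance} can be computed on the regular link $\Lambda_{\delta,T}$. There they are the largest value of $\chi(R)$ and the number of rulings attaining it. This proves (ii). \qed

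\begin{thebibliography}{CMU02}

\bibitem[AM10]{AM10} S. Alexakis and R. Mazzeo, \emph{Renormalized area and properly embedded minimal surfaces in hyperbolic 3-manifolds}, Comm. Math. Phys. \textbf{297} (2010).

\bibitem[All72]{All72} W. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972).

\bibitem[And82]{And82} M. Anderson, \emph{Complete minimal varieties in hyperbolic space}, Invent. Math. \textbf{69} (1982).

\bibitem[BB23]{BB23} J. Bernstein and A. Bhattacharya, \emph{Minimal surfaces and Colding--Minicozzi entropy in complex hyperbolic space}, arXiv:2307.08128.

\bibitem[Bry87]{Bry87} R. Bryant, \emph{Minimal Lagrangian submanifolds of K\"ahler--Einstein manifolds}, Lecture Notes in Math. \textbf{1255}, Springer, 1987.

\bibitem[CMU02]{CMU02} I. Castro, C. Montealegre and F. Urbano, \emph{Minimal Lagrangian submanifolds in the complex hyperbolic space}, Illinois J. Math. \textbf{46} (2002).

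\bibitem[CP05]{CP05} Yu. Chekanov and P. Pushkar', \emph{Combinatorics of fronts of Legendrian links and the Arnol'd 4-conjectures}, Russian Math. Surveys \textbf{60} (2005).

\bibitem[Fin21]{Fin21} J. Fine, \emph{Knots, minimal surfaces and $J$-holomorphic curves}, arXiv:2112.07713.

\bibitem[Fis11]{Fis11} J. Fish, \emph{Target-local Gromov compactness}, Geom. Topol. \textbf{15} (2011).

\bibitem[Fuc03]{Fuc03} D. Fuchs, \emph{Chekanov--Eliashberg invariant of Legendrian knots: existence of augmentations}, J. Geom. Phys. \textbf{47} (2003).

\bibitem[Gol99]{Gol99} W. Goldman, \emph{Complex hyperbolic geometry}, Oxford University Press, 1999.

\bibitem[HLL13]{HLL13} Z. Huang, J. Loftin and M. Lucia, \emph{Holomorphic cubic differentials and minimal Lagrangian surfaces in $\CH$}, Math. Res. Lett. \textbf{20} (2013); arXiv:1201.3941.

\bibitem[Joy05]{Joy05} D. Joyce, \emph{$U(1)$-invariant special Lagrangian 3-folds. I. Nonsingular solutions}, Adv. Math. \textbf{192} (2005).

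\bibitem[Joy15]{Joy15} D. Joyce, \emph{Conjectures on Bridgeland stability for Fukaya categories of Calabi--Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow}, EMS Surv. Math. Sci. \textbf{2} (2015).

\bibitem[Lee98]{Lee98} Y.-I. Lee, \emph{The deformation of Lagrangian minimal surfaces in K\"ahler--Einstein surfaces}, J. Differential Geom. \textbf{50} (1998).

\bibitem[LM13]{LM13} J. Loftin and I. McIntosh, \emph{Minimal Lagrangian surfaces in $\CH$ and representations of surface groups into $SU(2,1)$}, Geom. Dedicata \textbf{162} (2013).

\bibitem[LM19]{LM19} J. Loftin and I. McIntosh, \emph{Equivariant minimal surfaces in $\CH$ and their Higgs bundles}, Asian J. Math. \textbf{23} (2019).

\bibitem[LP17]{LP17} J. Lotay and T. Pacini, \emph{From minimal Lagrangian to $J$-minimal submanifolds: persistence and uniqueness}, arXiv:1704.08226.

\bibitem[McD91]{McD91} D. McDuff, \emph{The local behaviour of holomorphic curves in almost complex 4-manifolds}, J. Differential Geom. \textbf{34} (1991).

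\bibitem[MS12]{MS12} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[MW95]{MW95} M. Micallef and B. White, \emph{The structure of branch points in minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. \textbf{141} (1995).

\bibitem[Oh90]{Oh90} Y.-G. Oh, \emph{Second variation and stabilities of minimal Lagrangian submanifolds in K\"ahler manifolds}, Invent. Math. \textbf{101} (1990).

\bibitem[Rut06]{Rut06} D. Rutherford, \emph{The Bennequin number, Kauffman polynomial, and ruling invariants of a Legendrian link: the Fuchs conjecture and beyond}, Int. Math. Res. Not. (2006); arXiv:math/0511097.

\bibitem[SW01]{SW01} R. Schoen and J. Wolfson, \emph{Minimizing area among Lagrangian surfaces: the mapping problem}, J. Differential Geom. \textbf{58} (2001).

\bibitem[TY02]{TY02} R. Thomas and S.-T. Yau, \emph{Special Lagrangians, stable bundles and mean curvature flow}, Comm. Anal. Geom. \textbf{10} (2002).

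\bibitem[TT78]{TT78} F. Tomi and A. Tromba, \emph{Extreme curves bound embedded minimal surfaces of the type of the disc}, Math. Z. \textbf{158} (1978).

\end{thebibliography}

\end{document}
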